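# Sampling Matchings in Nearly Linear Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the parallel complexity of generating a random matching. Given a simple graph with $n$ vertices and $m$ edges, and a fixed activity $\lambda_0>0$, our algorithm samples from the monomer–dimer distribution
$$\mu(X)\propto\lambda_0^{|X|}$$
to total variation error $\epsilon$. It uses $(m+n)\,\mathrm{polylog}(n/\epsilon)$ work and $\mathrm{polylog}(n/\epsilon)$ depth, with no assumption on the degrees. The best previous depth at nearly linear work was $\tilde O(\min\{\Delta,m^{1/3},\sqrt n\})$, where $\Delta$ is the maximum degree. The algorithm descends a short chain of matching distributions. Samples from one level are extended greedily, and are then turned into an accurate sample from the next level by exchanging alternating paths and cycles.

## 1 Introduction

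Generating a random matching is one of the oldest problems in the theory of approximate sampling. Jerrum and Sinclair [JS89] gave a polynomial-time algorithm for every graph. Miao and Yin [MY26] recently showed that at any fixed activity the Glauber dynamics mixes in nearly linear time, so the sequential problem is now understood up to logarithmic factors.

A parallel sampler is judged by two quantities:

- **Work:** the number of operations it performs.
- **Depth:** the length of the longest sequence of operations in which each depends on the previous one.

Liu and Yin [LY22] listed as a major challenge the design of a sampler with polynomial work and polylogarithmic depth for matchings in graphs of unbounded degree. Miao and Yin asked for small depth together with nearly linear work. The strongest form of these questions is:

> *Can a random matching of an arbitrary graph be generated in nearly linear work and polylogarithmic depth?*

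Earlier parallel samplers simulate a local Markov chain. Using the simulation of [LY22], Harris, Kolmogorov, Liu, Yin and Zhang [HKLYZ26] obtained depth $\tilde O(\Delta^4)$ on $\tilde O(m\Delta)$ processors. The sampler of [MY26] has nearly linear work and depth $\tilde O(\min\{\Delta,m^{1/3},\sqrt n\})$.

There is a natural obstacle to this approach. In a $\Delta$-regular graph only about a $\Delta^{-1/2}$ fraction of the vertices are unmatched [KK98]. A local chain inserts edges only at unmatched vertices, so it replaces a constant fraction of the matching through long sequences of dependent moves.

### 1.1 Our Contributions

We answer the question affirmatively for every fixed activity, and in particular for uniformly random matchings (Theorem 3.4). The exponent of the logarithm is a large absolute constant, which we have not tried to optimize. The result does not cover perfect matchings.

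After a reduction to a small activity, we build a chain of distributions $\mu_0,\mu_1,\dots,\mu_d$. The first is the target, and the later ones have fewer and fewer edges. A sample of $\mu_j$ is produced in three steps.

1. Draw polylogarithmically many independent samples of $\mu_{j+1}$, in parallel.
2. Extend each by a random greedy process. We call the results *guides*. A guide resembles a sample of $\mu_j$ locally, but may be far from one in total variation.
3. Take one guide as the current matching, and let it exchange randomly chosen alternating paths and cycles with each of the others in turn.

The recursive calls do not depend on one another, so depth adds across levels. Their number multiplies, but their size falls faster. The main technical result is that Step 3 contracts relative entropy to $\mu_j$, although the guides have the wrong distribution.

Several ingredients are known.

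- Exchanging components of two matchings underlies [JS89] and the quadratic dynamics of [RSW92]. It is an instance of a replica cluster move [Hou01].
- We use Poisson auxiliary variables as in [ZD19], and the Hubbard–Stratonovich transformation as in [MS10].
- Lemma 5.8 uses the rectangle property of two-party protocols, as in [BJKS04].
- The reduction to small activity is the field dynamics of [CFYZ21], analyzed as in [AJKPV22, CE22] with the covariance bound of [CCZ26].
- The numerical tools are the parallel solver for symmetric diagonally dominant (SDD) systems of [PS14], and the sparse factorization of such matrices used for Gaussian sampling in [CCLPT14].

## 2 Background and Notation

We work on a CREW PRAM with unit-cost real arithmetic, elementary functions and uniform random variables. From now on $n$ denotes a sufficiently large number that bounds both $|V|$ and $1/\epsilon$. Put
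$$L=\lceil 2\ln^2 n\rceil,\quad K=L^9,\quad W=KL^2,\quad \eta=\frac1{WL^4},\quad N=\frac{L^2}{\eta}=KL^8,\quad \lambda=L^{-c_0},$$
where $c_0$ is a sufficiently large absolute constant.

A quantity is *negligible* if it is at most $e^{-cL}$ for an absolute constant $c>0$. Negligible quantities remain so after taking square roots or multiplying by $n^{O(1)}$. An event holds *with high probability* (w.h.p.) if its complement has negligible probability. We write $D(\cdot\|\cdot)$ for relative entropy.

An unmatched vertex is a *hole*, and $H_v$ is the indicator that $v$ is a hole. Given weights on edges and holes, the weight of a matching is the product of the weights of its edges and holes. We write $Z(R)$ for the total weight of the matchings of $G[R]$. The *activity* of an edge is its weight divided by the hole weights of its endpoints. The normalized distribution depends only on the activities.

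The union of two matchings splits into *components*: alternating paths, alternating cycles, doubled edges and common holes. To *swap* a component is to exchange the two matchings on it. This preserves the product of their weights.

**Fact 2.1.** *For any weights, $\sum_v|\mathrm{Cov}(H_u,H_v)|\le2\,\mathbb EH_u$.*

*Proof.* For independent samples $X,X'$, the covariance is $\frac12\mathbb E(H_u-H'_u)(H_v-H'_v)$. Given the union, the components are oriented independently and uniformly. Hence only $v=u$ and the other end of the path from $u$ contribute. ∎

The next lemma says that a mean-field approximation is accurate when activities are small. Related estimates from the same vertex recursion appear in [KK98, YZ26].

**Lemma 2.2 (Mean Field).** *Suppose the hole weights $a_v$ and edge weights $\omega_{uv}$ satisfy $a_v+\sum_u\omega_{uv}=1$ and $\omega_{uv}\le\Lambda a_ua_v$. For $v\notin S$ let $\rho=Z(V-S-v)/Z(V-S)$ and $\Gamma=1+\Lambda+\Lambda a(S)$, where $a(S)=\sum_{u\in S}a_u$. Then $1/\Gamma\le\rho\le\Gamma$.*

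*Proof.* We use downward induction on $S$. We have $1/\rho=a_v+\sum_{u\notin S}\omega_{uv}\rho_u$, where by induction each $\rho_u$ is within a factor $\Gamma'=\Gamma+\Lambda a_v$ of $1$. Thus $1/\rho\le a_v+(1-a_v)\Gamma'\le\Gamma$, and
$$\frac1\rho\ge a_v+\frac{1-a_v-\Lambda a_va(S)}{\Gamma'}\ge\frac{1+\Lambda a_v}{\Gamma+\Lambda a_v}\ge\frac1\Gamma.\qquad∎$$

The following two reductions are proved in Appendices A and B.

**Lemma 2.3 (Small Activity).** *For fixed $\lambda_0$, sampling at activity $\lambda_0$ with error $n^{-2}$ reduces to $L^{O(1)}$ successive samples at activity $\lambda/2$ on induced subgraphs. Each round has nearly linear work and polylogarithmic depth in addition to the sample.*

**Lemma 2.4 (Scaling).** *In $(m+|V|)L^{O(1)}$ work and $L^{O(1)}$ depth we can find, w.h.p., hole weights $p_v\ge1/n$ and edge weights $x_{uv}\ge n^{-3}$ such that*
$$p_v+\sum_ux_{uv}=1,\qquad x_{uv}\le\lambda p_up_v,$$
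*and the resulting distribution is within negligible total variation distance of the one with activity $\lambda/2$.*

We fix such $p$ and $x$ until the appendices.

## 3 Overview

To make the distribution sparser, we remove a fraction $\theta_e$ of the weight of each edge and add the removed amount to the hole weights of both endpoints. This keeps the hypotheses of Lemma 2.2.

Define the *class* of $v$ to be $\lfloor\log_2(1/p_v)\rfloor$. Let $\kappa_{uv}=\max(p_u,p_v)$ and $s_j=\max(1,K^{j-2})$. Let $d\ge2$ be the least index with $s_d^2\ge m$.

**Definition 3.1 (Thinning Chain).** Let $\theta^0_e=0$. Let $\theta^1_e=\kappa_e/L$ if the endpoints of $e$ are in different classes, and $\theta_e^1=0$ otherwise. For $j\ge2$ let $\theta^j_e=s_j\kappa_e$ if this is at most $1/2$, and $\theta^j_e=1$ otherwise. The distribution $\mu_j$ has edge weights $(1-\theta^j_e)x_e$ and hole weights
$$a^j_v=p_v+\sum_u\theta^j_{uv}x_{uv}.$$

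The first level deals with vertices whose neighbors have much larger $p$. It is the only level at which a hole weight can grow by more than a polylogarithmic factor.

**Lemma 3.2.**

1. *For $j\ge1$, $a_v^{j+1}\le2Ka_v^j$.*
2. *If $\theta^j_{uv}<1$ and $p_u\ge p_v$, then $\theta^{j+1}_{uv}\le2Ka_u^j$ and $x_{uv}\le\lambda a_u^ja_v^j/s_j^2$.*

*Proof.* For $j\ge2$ we have $\theta^{j+1}\le2K\theta^j$. For $j=1$, an edge at $v$ has $\theta^2\le2L\theta^1$ if it joins two classes, and $\theta^2\le4p_v$ otherwise. This proves (1).

For $j\le1$, part (2) follows from $\theta^{j+1}_{uv}\le2p_u$ and $a^j\ge p$. For $j\ge2$, each endpoint $w$ of $uv$ has $s_jp_w\le1/2$, and every edge at $w$ has $\theta^j\ge s_jp_w$. So $a^j_w\ge s_jp_w$, which gives both claims. ∎

Thus the activities of $\mu_j$ sum to at most $\lambda m/s_j^2$, a bound that eventually falls by $K^2$ per level. Our main lemma shows that far fewer than $K^2$ samples suffice to descend one level.

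**Lemma 3.3 (Descending One Level).** *After $(m+|V|)L^{O(1)}$ work of shared preprocessing, $N+1$ independent samples of $\mu_{j+1}$, given as edge lists, can be turned into a sample within total variation distance $n^{-10}$ of $\mu_j$ using $(1+m/s_j^2)L^{O(1)}$ work. Both stages have depth $L^{O(1)}$.*

Sections 4 and 5 prove this lemma. It implies our main result.

**Theorem 3.4 (Parallel Sampling of Matchings).** *Fix $\lambda_0>0$. Given a simple graph $G=(V,E)$ with $m$ edges and $0<\epsilon\le1/2$, we can sample within total variation distance $\epsilon$ of $\mu(X)\propto\lambda_0^{|X|}$ in work $O_{\lambda_0}((m+|V|)\log^c(|V|/\epsilon))$ and depth $O_{\lambda_0}(\log^c(|V|/\epsilon))$, for an absolute constant $c$.*

*Proof.* By Lemmas 2.3 and 2.4 it suffices to sample $\mu_0$ with error $n^{-6}$. We may assume $m\ge1$.

To sample $\mu_d$, draw a Poisson multiset of edges whose intensities are the activities, and accept it if it is a matching. The total intensity is at most $\lambda$, so $L$ trials suffice w.h.p. With precomputed prefix sums this takes $L^{O(1)}$ work.

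Now apply Lemma 3.3 recursively. There are $(N+1)^j\le2^{-j}K^4s_j^2$ calls at level $j$, and $s_j^2\le K^2m$. So the work apart from preprocessing is
$$\sum_{j\le d}(N+1)^j(1+m/s_j^2)L^{O(1)}=mL^{O(1)}.$$
The calls at one level run in parallel, and $d\le L$. There are at most $n^3$ calls, and their errors add. Aborting any run that exceeds its budget makes the bounds worst-case. ∎

## 4 Greedy Guides

Fix $j<d$. We move from $\theta^{j+1}$ to $\theta^j$ during a time interval $[0,T]$. For $j\ge1$, let $T=\ln 2K$ and
$$\theta_e(t)=\theta_e^j+\frac{e^{T-t}-1}{e^T-1}\,(\theta_e^{j+1}-\theta_e^j).$$
For $j=0$ we use one phase of length $\ln n$ for each class $k\ge1$, in decreasing order of $k$. In phase $k$, the edges whose endpoint of smaller $p$ has class $k$ move by the same formula, with $\ln n$ in place of $T$. In this case $T$ denotes the total length of the phases.

Define
$$a_v(t)=p_v+\sum_u\theta_{uv}(t)x_{uv},\qquad r_{uv}(t)=\frac{-\theta'_{uv}(t)\,x_{uv}}{a_u(t)a_v(t)},\qquad b_v(t)=\sum_ur_{uv}(t)a_u(t)=-\frac{a_v'(t)}{a_v(t)},$$
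and abbreviate $a_v=a_v(T)=a_v^j$. Lemma 3.2 and the bounds $1/n\le a_v(t)\le1$ give
$$T\le L,\qquad r_e(t)\le2\lambda/s_j^2,\qquad b_v(t)\le1.\tag{1}$$

A *tile* is one of the following.

- An *old* edge $e$, of weight $(1-\theta_e^{j+1})x_e$. Its endpoints have *lifetime* $0$.
- A *new* edge $e$ with a time $t$, of weight density $-\theta'_e(t)x_e$. Its endpoints have lifetime $t$.
- A hole $v$, of weight $a_v$ and lifetime $T$.

A *tiling* of $R\subseteq V$ is a partition of $R$ into tiles. Let $\pi_R$ be the law on tilings proportional to the product of the weights, and let $\pi=\pi_V$. Forgetting the labels of the edges turns $\pi$ into $\mu_j$.

Conversely, we give a matching *fresh labels* by labeling its edges independently, in proportion to the tile weights. By Lemma 3.2,
$$\Pr[uv\text{ is labeled new}]\le2K\max(a_u,a_v).\tag{2}$$
Sums over tiles include integrals over times, and probabilities of tiles are densities where appropriate. We write $t_v$ for the lifetime of $v$, and $A_v(t)=\mathbf 1[t<t_v]$.

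**The guide.** Take a sample of $\mu_{j+1}$ and label its edges old. Draw a Poisson process $\Pi$ of points $(e,t)$ with intensity $r_e(t)/\lambda$, and mark each point with probability $\lambda$. Go through the marked points in time order, and add $(e,t)$ as a new edge if both endpoints are still unmatched. The resulting tiling $Y$ is the guide. Let $\Pi^\circ$ be the set of points not added, with their marks forgotten.

Put $\beta=-\ln(1-\lambda)$. For any vector of lifetimes define
$$U=\sum_v\ln a_v(t_v)+\beta\,\#\{(uv,t)\in\Pi^\circ:\ t<\min(t_u,t_v)\}.\tag{3}$$

**Lemma 4.1 (Law of a Guide).** *Given $\Pi^\circ$, the law of $Y$ is proportional to $\pi e^{-U}$. Given $Y$, the process $\Pi^\circ$ is Poisson with intensity $(r_{uv}/\lambda)(1-\lambda A_uA_v)$.*

*Proof.* Up to a constant, the joint density is the $\mu_{j+1}$-weight of the old edges, times $r_e(t)$ for each new edge, times $(r_{uv}/\lambda)(1-\lambda A_uA_v)$ for each point of $\Pi^\circ$. The first two factors multiply to the $\pi$-weight of $Y$ times $\prod_va_v(0)/a_v(t_v)$. ∎

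An unmatched vertex $v$ becomes matched at rate $b_v+\Phi_v$, where
$$\Phi_v(t)=\sum_ur_{uv}(t)\,(A_u(t)-a_u(t)).$$

**Lemma 4.2 (Concentration of the Greedy Process).** *W.h.p., for all $v$ and $t<T$ we have $|\Phi_v(t)|\le\lambda^{1/3}$, and $\sum_ur_{uv}(t)A_u(t')=O(1)$ whenever $t-1\le t'\le t$.*

*Proof.* Let $\Xi_u(t)=\int_0^t\Phi_u$. Stop the process when some $|\Phi_u|$ exceeds $1/L$, so that $|\Xi_u|\le1$. Each $M_u=A_ue^{\Xi_u}/a_u(\cdot)$ is a martingale. For fixed $v$ and $t$, consider the martingale
$$S(t')=\sum_ur_{uv}(t)a_u(t)\,(M_u(t')-1),\qquad t'\le t.$$

Its initial value is $\sum_uc_uH_u-b_v(t)$, where $H$ refers to the sample of $\mu_{j+1}$, $0\le c_u\le2\lambda$, and $\sum_uc_ua_u(0)=b_v(t)\le1$. By Lemma 2.2, $\mathbb EH_u$ is within a factor $1+\lambda$ of $a_u(0)$. By Fact 2.1, tilting by $e^{yS(0)}$ changes $\mathbb EH_u$ by a factor of at most $e^{4\lambda|y|}$. Hence $\ln\mathbb Ee^{yS(0)}=O(\lambda|y|+\lambda y^2)$ for $|y|\le1/\lambda$.

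The jumps of $S$ are $O(\lambda)$. While $|S|\le1$, its predictable quadratic variation grows at rate $O(\lambda)$. By the Chernoff and Freedman inequalities, w.h.p. $|S|\le\phi:=L\sqrt\lambda$ throughout. The coefficients are $n^{O(1)}$-Lipschitz in $t$ within each phase. So a union bound over a grid gives $|S|=O(\phi)$ for all $v$, $t$ and $t'$.

Since $A_u/a_u(\cdot)=M_ue^{-\Xi_u}$, up to and including the stopping time we have
$$|\Phi_v(t)|\le O(\phi)+2b_v(t)\max_{u:\,r_{uv}(t)>0}|\Xi_u(t)|.\tag{4}$$
For $j\ge1$, Grönwall's inequality gives $|\Phi_v|=O(\phi e^{2T})=O(K^2\phi)$.

For $j=0$, let $\Xi^*$ be the largest value of any $|\Xi_u|$. Let $\Xi^-$ be the largest value that any $|\Xi_u|$ takes before the phase of $u$'s own class begins. (For class $0$ that phase never begins.) Before that phase, $\int b_u\le1/L$ by the definition of $\theta^1$. During it, $\int b_u\le\ln n$, and the neighbors occurring in (4) have not begun their own phases. After it, $\Phi_u=0$. Therefore
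$$\Xi^-\le O(L\phi)+2\Xi^*/L,\qquad\Xi^*\le O(L\phi)+(1+2\ln n)\,\Xi^-.$$
It follows that $\Xi^*$ and all $|\Phi_v|$ are $O(L^2\phi)$.

In both cases the process is never stopped, and the first claim follows. The second follows from the bound on $S$ and $a_u(t')\le e\,a_u(t)$. ∎

For a matching $X$, let $F_v(X)$ be the expectation of $\int_0^T\sum_ur_{uv}(t)A_u(t)\,dt$ when $X$ receives fresh labels. It is a sum over the edges and holes of $X$ of terms at most $4\lambda L$.

**Lemma 4.3 (Properties of a Guide).** *W.h.p. the following hold.*

1. *Every edge has at most $10L$ points of $\Pi$.*
2. *For every $v$, $\sum_{u\text{ a hole of }Y}x_{uv}/a_u\le9$ and $F_v(Y)\le9L$.*
3. *For all $v$ and $t$, $\ \big|\beta\,\#\{(uv,t')\in\Pi^\circ:t'<\min(t,t_u)\}-\int_0^tb_v\big|\le\lambda^{1/4}$.*
4. *Changing at most $2W$ of the lifetimes of $Y$, in any way, changes $U$ by at most $\lambda^{1/5}$.*

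*Proof.* Part (1) follows from (1) and Poisson tail bounds.

For (2), take $k\le L$ disjoint tiles. We claim that the probability that they all occur and Lemma 4.2 holds is at most $2^k$ times the product of their weights. Consider first the event that the old tiles occur and the other vertices involved start unmatched. By Lemma 2.2, its probability is at most $(1+2\lambda L)^{2k}$ times the product of the old weights and the relevant $a_u(0)$.

Each of those vertices must then wait until its prescribed lifetime. The rate at which some waiting vertex is matched is at least $\sum_u(b_u-\lambda^{1/3}-4\lambda L)$, summed over the waiting vertices. So waiting contributes at most $(1+o(1))\,a_u(t_u)/a_u(0)$ per vertex. Each new edge contributes $r_e(t)$. Multiplying these factors proves the claim.

Now let $c$ be a function on tiles with values in $[0,1/L]$ and weighted sum $\bar c$. By the claim, on the event of Lemma 4.2 the $L$-th moment of $\sum_{\tau\in Y}c(\tau)$ is at most $(2\bar c+1)^L$. So the sum is at most $3(2\bar c+1)$ w.h.p. The first sum in (2) has $\bar c\le1$. The second has $\bar c=\int_0^Tb_v\le L$, because the tiles at $u$ with lifetime above $t$ have total weight $a_u(t)$.

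For (3), condition on $Y$. By Lemmas 4.1 and 4.2, $\beta$ times the Poisson count has mean $\int_0^tb_v+O(L\lambda^{1/3})$. W.h.p. its deviation is $O(L\sqrt\lambda)$, uniformly in $t$.

By (3) and $(\ln a_v)'=-b_v$, changing one lifetime changes $U$ by at most $2\lambda^{1/4}$. By (1), each pair of changed vertices contributes a further $O(\lambda L)$. This gives (4). ∎

## 5 Exchange Steps: Construction and Analysis

A component $C=(C_X,C_Y)$ of two tilings $X,Y$ records the tiles of each. We write $\bar C=(C_Y,C_X)$. A vertex is *special* if it has positive lifetime in $X$ or in $Y$. Only special vertices change lifetime in a swap.

The *load* of $C$ at a vertex $v$ is $\beta$ times the number of points $(uv,t)\in\Pi^\circ$ with $u\in C$ and $t$ between the two lifetimes of $u$. It is the same for $C$ and $\bar C$.

An **exchange step** updates a matching $X$ as follows.

1. Give $X$ fresh labels, and take an independent guide $(Y,\Pi^\circ)$.
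2. Go through the components in order of their smallest vertices. A component is *admissible* if it has at most $W$ special vertices and, together with the components already selected, puts load at most $1/(2WL^2)$ on every vertex. Select each admissible component with probability $\eta$.
3. For a $0/1$ vector $z$ indexed by the selected components, let $Y^z$ be $Y$ after the indicated swaps. Since (3) has only pair interactions, we can write
$$U(Y^z)=U(Y)+\ell^\top z+\tfrac12z^\top Jz,$$
with $J$ symmetric and zero on the diagonal. Put $\Sigma=L^{-2}I-J$ and $c=-\ell-\frac12L^{-2}\mathbf 1$, and draw $g\sim\mathcal N(c,\Sigma)$.
4. Swap each selected component $C$ independently with probability $1/(1+e^{-g_C})$. Return the new $X$ without its labels.

The absolute sum of row $C$ of $J$ is at most the total selected load on the special vertices of $C$, which is at most $L^{-2}/2$. So $\Sigma$ is SDD and $\Sigma\succeq\frac12L^{-2}I$.

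The algorithm for Lemma 3.3 starts from one guide and performs $N$ exchange steps.

We analyze a step one component at a time. A *history* $h$ consists of $\Pi^\circ$ and the *outcomes* of the first few components. The outcome of a component lists its original tiles, whether it was selected, its coordinate of $g$, and whether it was swapped. Let $R$ be the set of remaining vertices. For a law $\nu$ on tilings, $\nu(C_X)$ denotes the probability of containing the tiles $C_X$.

**Lemma 5.1 (Conditional Structure).**

1. *Given $h$, the restrictions of $X$ and $Y$ to $R$ are independent. The law $\nu_h$ of the first is obtained by conditioning only on the revealed tiles of $X$. The law of the second is $\gamma_h\propto\pi_Re^{-U_h}$, where*
$$U_h=U+\tfrac12(g-c)^\top\Sigma^{-1}(g-c)$$
*and $g,c,\Sigma$ are restricted to the selected components in $h$.*
2. *Let $P_0(C)=\pi_R(C_X)\gamma_h(C_Y)$, and let $\chi(C)$ be the probability of a swap given $h$ and given that the next component is $C$. Then $P_0(C)\chi(C)=P_0(\bar C)\chi(\bar C)$.*

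*Proof.* Revealing a component imposes one condition on $X$ and another on $Y$. The selections and the restricted $\Sigma$ depend only on revealed data. The restricted $c$ depends only on revealed data and on $Y$. This proves (1).

For (2), let $X\sim\pi$. Fix the components up to and including the next one, apart from the orientations of the selected ones. Fix also the selections and the rest of $Y$. Relative to a reference orientation, the orientation $z$ has probability proportional to $e^{-U(Y^z)}$, hence to $\exp(c^\top z+\frac12z^\top\Sigma z)$.

Suppose the algorithm runs from orientation $z$, and negate the coordinates of its Gaussian vector where $z_C=1$. Direct substitution shows that the resulting vector $g$ has law $\mathcal N(c+\Sigma z,\Sigma)$. So the joint density of $(z,g)$ is proportional to $e^{g^\top z}$ times a function of $g$. Given $g$, the old orientations are therefore independent with log-odds $g$. Step 4 draws the new orientations independently from this same law. Hence the old and new orientations of the next component are exchangeable given $h$. ∎

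### 5.1 Regular Measures

We next isolate the properties of $\gamma_h$ that we need. They survive the removal of vertices.

**Definition 5.2.** Let $\gamma\propto\pi_Re^{-U'}$, where $U'$ is a function of the lifetimes. A tiling of $R$ is *regular* if

- $\sum_{u\text{ a hole}}x_{uv}/a_u\le9$ for all $v\in R$, and
- changing at most $2W$ of its lifetimes changes $U'$ by at most $L^{-2}$.

The measure $\gamma$ is *$\delta$-regular* if irregular tilings have probability at most $\delta$.

Throughout this subsection $\gamma$ is $\delta$-regular for a negligible $\delta$.

**Lemma 5.3 (Single Tiles).** *Every tile $\tau$ satisfies $\pi_R(\tau)\le2n^2\gamma(\tau)$. The tiles at a given vertex with $\pi_R(\tau)<n^{-3}\gamma(\tau)$ have total $\gamma$-probability at most $2\delta$.*

*Proof.* Let $w$ be the weight of $\tau$ divided by the hole weights of its vertices. From any tiling we can delete the edges meeting $\tau$ and insert $\tau$. This changes at most four lifetimes. There are at most $n^2$ choices for the deleted edges, and activities are at most $1$. So $\pi_R(\tau)\ge w/n^2$ and $\gamma(\tau)\ge w/(2n^2)$.

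Replacing $\tau$ by holes gives $\pi_R(\tau)\le w$ and $\gamma(\tau,\text{regular})\le2w$. Both claims follow. ∎

**Lemma 5.4 (Short Components).** *Let $Y\sim\gamma$, and let $X$ be any independent matching of $R$ with fresh labels. W.h.p. every component $C$ has $\sum_{v\in C}a_v=O(L)$ and at most $W$ special vertices.*

*Proof.* Fix the matching $X$ and a starting vertex $u_1$. Reveal the $Y$-tile of $u_i$. If it is an edge, follow it and then follow the $X$-edge at its other end, arriving at $u_{i+1}$. Stop at a hole or on closing a cycle. Just before the $i$-th reveal, let $q_i$ be the conditional probability that $u=u_i$ is a hole of $Y$, and let $\delta_i$ be the conditional probability that $Y$ is irregular.

Map a regular tiling containing an edge $uw$ to the tiling in which $u$ and $w$ are holes. The factor $e^{-U'}$ changes by at most a factor $2$. For a fixed image, the possible $w$ satisfy $\sum_wx_{uw}/a_w\le10$, by the regularity of any one preimage. Therefore $1-q_i\le20q_i/a_u+\delta_i$, and so
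$$a_{u_i}\le21q_i+\delta_i.$$
By Lemma 3.2, the new tiles on an edge $uw$ with $p_u\ge p_w$ have total weight at most $2Ka_ux_{uw}$. So the same map shows that such a tile is revealed with conditional probability at most $40Kq_i+\delta_i$.

The walk stops at a hole, so $\sum_iq_i\le L+1$ except with probability $e^{-L}$. Also $\sum_i\delta_i\le1$ except with probability $n\delta$. Hence w.h.p. $\sum_ia_{u_i}=O(L)$. By Freedman's inequality, w.h.p. only $O(KL)$ new edges are revealed from their endpoint of larger $p$.

Take a union bound over $u_1$. Two walks in opposite directions visit every vertex of a component as some $u_i$, and reveal each of its $Y$-edges from both ends. This bounds $\sum_{v\in C}a_v$ and the number of new $Y$-edges. By (2), the number of new $X$-edges is also $O(KL)$ w.h.p. A component contains at most two holes. ∎

We *explore* the component of a vertex $v$ as follows. Reveal the $X$-tile of $v$. Call a vertex *pending* if its $X$-tile is known and its $Y$-tile is not. While there is a pending vertex, reveal the $Y$-tile of the smallest one, and then the $X$-tile of the other endpoint if it is unknown. There are never more than two pending vertices.

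The next lemma says that such an exploration cannot tell $\gamma$ from $\pi_R$, however long it runs.

**Lemma 5.5 (Stable Likelihood Ratio).** *Let $S\subseteq R$ consist of one or two pending vertices. Let $X\sim\pi_{R-S}$ and $Y\sim\gamma$ be independent. Let $B_k$ be the ratio of the $\pi_R$-probability to the $\gamma$-probability of the $Y$-tiles found in the first $k$ reveals. W.h.p. $B_k\in[1/2,2]$ for all $k$.*

*Proof.* View $X$ as a sample of $\pi_R$ conditioned on having holes at $S$, an event of probability at least $n^{-2}$. Let $f=d\gamma/d\pi_R$. Let $Y^*$ be $Y$ after swapping the components that meet $S$, and put $\Theta=f(Y^*)/f(Y)$.

Let $\mathcal E$ be the event $|\ln\Theta|>L^{-2}$. By Lemma 5.4 and regularity, $(\pi_R\otimes\gamma)(\mathcal E)$ is negligible. The swap preserves both $\pi_R\otimes\pi_R$ and $\mathcal E$. So $\Pr[\mathcal E]$ and $\mathbb E[\Theta\mathbf 1_{\mathcal E}]$ are each at most $n^2(\pi_R\otimes\gamma)(\mathcal E)$, which is negligible.

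Let $\mathcal F_k$ denote the first $k$ reveals, and put $M_k=B_k\,\mathbb E[f(X)\mid\mathcal F_k]$. The first factor moves only at $Y$-reveals and the second only at $X$-reveals. Each is a martingale, so $M_k$ is one too. At the end, $X$ and $Y$ are unrevealed on the same vertex set, and so the final value of $M_k$ is the conditional expectation of $\Theta$. Therefore
$$M_k=\mathbb E[\Theta\mid\mathcal F_k]=1+M_k'+M_k'',$$
where $M'$ and $M''$ are the martingales generated by $(\Theta-1)\mathbf 1_{\mathcal E^c}$ and $(\Theta-1)\mathbf 1_{\mathcal E}$.

We always have $|M'_k|\le2L^{-2}$. By Doob's inequality, w.h.p. $|M''_k|\le n^{-3}$ for all $k$. On that event, summing over $Y$-reveals only,
$$\ln B_k=\sum_{i\le k}\ln\frac{M_i}{M_{i-1}}=\sum_{i\le k}\frac{M'_i-M'_{i-1}}{\max(M_{i-1},1/2)}+O\Big(\sum_{i\le k}(M'_i-M'_{i-1})^2\Big)+O(1/n).$$
The first sum on the right is a martingale transform of $M'$ with bounded coefficients. By Burkholder's inequalities [Bur73], its maximum and the square function of $M'$ both have $q$-th moment norm $O(qL^{-2})$ for $q\ge2$. Take $q=L$ and apply Markov's inequality. ∎

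### 5.2 Typical Components

We return to the algorithm. Given a history $h$, explore the next component $C$. Let $B_k$ be the likelihood ratio of $\pi_R$ to $\gamma_h$ on the revealed $Y$-tiles. Call $C$ *typical* if

- $\chi(C)\ge\eta/3$,
- before each $Y$-reveal, the conditional law of the rest of $Y$ is $\delta$-regular, and
- no reveal multiplies $B_k$ by less than $n^{-3}$.

**Lemma 5.6.** *There is a negligible $\delta$ such that, w.h.p., all components in all $N$ steps are admissible and typical.*

*Proof.* By Lemma 4.3 and Markov's inequality, w.h.p. the law of a guide given $\Pi^\circ$ is regular with a negligible parameter. So Lemma 5.4 applies to every step.

It follows that w.h.p. each component has load $O(\lambda WL)$ at each vertex. By (2), it contributes $O(\lambda KL^2)$ to each $F_v(X)$ and $F_v(Y)$. Each selected component has $|\ell_C|\le\lambda^{1/5}$ and $\Sigma_{CC}=L^{-2}$, so w.h.p. $|g_C|\le1/2$. In that case it is swapped with probability at least $0.37$.

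We show by induction that w.h.p. $F_v(X)\le100L$ for all $v$ and all components are admissible. The bound on $F_v$ holds initially by Lemma 4.3.

Suppose it holds before a step. The total load of all components at $v$ is at most $\beta$ times the number of points $(uv,t)\in\Pi^\circ$ with $t$ below one of the two lifetimes of $u$. The lifetimes in $Y$ contribute $O(L)$ by Lemma 4.3(3). Those in $X$ contribute $O(L)$ w.h.p., by the bound on $F_v(X)$ and because the labels and $\Pi$ are independent. By a Chernoff bound, an $\eta$-random set of components therefore has load $O(\eta L)$. The cap is $\eta L^2/2$, so all components are admissible. Chernoff bounds for the selection and then for the swaps give
$$F_v(X_{\rm new})\le(1-\eta/3)F_v(X)+\eta F_v(Y)+3\eta\le100L.$$

Next we show that w.h.p. $Y|_R$ is regular for $U_h$ at every history of the step. Changing the lifetime of one $v\in R$ changes the restricted vector $c$ by a vector $\zeta$, and these changes add over different $v$. Each $|\zeta_C|$ is at most the load of $C$ at $v$. Thus $\|\zeta\|_1\le1$ and $\|\zeta\|_\infty=O(\lambda WL)$, so $\|\zeta\|_2\le\lambda^{1/3}$.

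Given $X,Y,\Pi^\circ$ and the selections, $\zeta^\top\Sigma^{-1}(g-c)$ is a centered Gaussian with variance at most $2L^2\lambda^{2/3}$. There are $n^{O(1)}$ choices of the length of the history, of $v$, and of $\zeta$. So w.h.p. all these variables are at most $\lambda^{1/4}$ in absolute value. Changing $2W$ lifetimes then changes $U_h$ by at most
$$\lambda^{1/5}+2W\lambda^{1/4}+4W^2L^2\lambda^{2/3}\le L^{-2}.$$

The restriction of a regular tiling to its unrevealed vertices is regular. Markov's inequality for conditional probabilities now gives the first two conditions for typicality, with $\delta$ the square root of the failure probability above. Lemma 5.3 gives the third. ∎

### 5.3 Contraction of Relative Entropy

Fix a history $h$. Let $P$ be the law of the next outcome. Extend $P_0$ to outcomes by taking it to be this law in the case $\nu_h=\pi_R$. Then
$$\frac{dP}{dP_0}=\alpha(C):=\frac{\nu_h(C_X)}{\pi_R(C_X)}.$$
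Labels are fresh, so $\alpha$ does not depend on them. Positive weights of $\mu_j$ are at least $n^{-4}$, so $\ln\alpha\le n^2$. Write $I_h=D(P\|P_0)$, and let $\xi_h$ be the $P$-probability that $C$ is not typical.

Call a law $Q$ on outcomes *fair* if the tiles that it leaves in $X$, completed by an independent sample of $\pi_{R-C}$, have law $\pi_R$. We allow $Q$ to swap any component. By Lemma 5.1(2), under $P_0$ the component after the swap decision still has law $P_0$. Hence $P_0$ is fair. We will find a fair law that is closer to $P$.

Put $\bar\alpha(C)=\alpha(\bar C)$, and let $\mathbb E_*$ denote expectation under the law $\pi_R(C_X)\pi_R(C_Y)$.

**Lemma 5.7.** $\mathbb E_*(\sqrt\alpha-1)^2\le4\,\mathbb E_*(\sqrt\alpha-\sqrt{\bar\alpha})^2$.

*Proof.* For any two laws $\nu,\nu'$ on tilings, $\sum_C\nu(C_X)\nu'(C_Y)=1$, where $C$ ranges over the possible components of a fixed vertex. Hence $\mathbb E_*(\alpha-1)(\bar\alpha-1)=0$.

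With $u=\sqrt\alpha$ and $w=\sqrt{\bar\alpha}$, this says that $\mathbb E_*(uw-1)^2=\mathbb E_*(u-w)^2$. The claim follows from $(u-1)(w+1)=(uw-1)+(u-w)$ and $w\ge0$. ∎

**Lemma 5.8 (One Component).** *There is a fair $Q$ with*
$$D(P\|Q)\le\big(1-\Omega(\eta/\ln n)\big)I_h+O(n^2\xi_h)+n^{-24}.$$

*Proof.* If $\gamma_h$ is not $\delta$-regular, then $\xi_h=1$ and we take $Q=P_0$. Assume that it is $\delta$-regular. Let $\delta'$ be the negligible failure probability in Lemma 5.5.

Call $C$ *steady* if all $B_k$ lie in $[1/2,2]$. Then $P_0(\text{not steady})\le\delta'$. Let $B=\pi_R(C_Y)/\gamma_h(C_Y)$ be the final ratio, and let $\mathcal G$ be the set of components that are typical and steady. Define
$$\mathcal D=\mathbb E_*\big[(\sqrt\alpha-\sqrt{\bar\alpha})^2;\ \mathcal G\big],\qquad\mathcal T=\mathbb E_P\big[\ln\alpha;\ \alpha>n^{100}\big].$$
We bound $I_h$ in terms of these two quantities, and then give a fair law that gains each of them.

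*Bounding $I_h$.* Splitting according to whether $\alpha>n^{100}$ gives
$$P(\mathcal G^c)\le\xi_h+\mathcal T+n^{100}\delta'.$$
Stop the exploration at the first moment $k$ at which a condition defining $\mathcal G$ fails. Then $\mathbb E_*[\alpha;\mathcal G^c]=\mathbb E_P[B_k;\mathcal G^c]$. If $B_k>4$, the last reveal was made from a $\delta$-regular law and multiplied the ratio by more than $2$. Such a reveal has conditional probability at most $\delta'$ by Lemma 5.5, and its factor is at most $2n^2$ by Lemma 5.3. Hence
$$\mathbb E_*[\alpha;\mathcal G^c]\le4P(\mathcal G^c)+4n^3\delta'.$$

By Lemma 5.7 and the symmetry $C\leftrightarrow\bar C$,
$$\mathbb E_*(\sqrt\alpha-1)^2\le8\mathcal D+8\,\mathbb E_*[\alpha;\mathcal G^c].$$
On steady components, $P_0$ is at most twice the law defining $\mathbb E_*$. So
$$\mathbb E_{P_0}(\sqrt\alpha-1)^2\le2\,\mathbb E_*(\sqrt\alpha-1)^2+P(\mathcal G^c)+\delta'.$$
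Finally, $\alpha\ln\alpha-\alpha+1=O(\ln n)(\sqrt\alpha-1)^2$ for $\alpha\le n^{100}$. Altogether, up to a negligible additive term,
$$I_h\le O(\ln n)\,(\mathcal D+\mathcal T+\xi_h).\tag{5}$$

*The first fair law.* Let $P'$ be the law under $P$ of the component after the swap decision. By Lemma 5.1(2), $dP'/dP_0=(1-\chi)\alpha+\chi\bar\alpha$, and
$$I_h=\mathbb E_{P_0}\big[(1-\chi)\,\alpha\ln\alpha+\chi\,\bar\alpha\ln\bar\alpha\big].$$
Let $Q_1$ draw the resulting component from $P_0$, and draw the rest of the outcome from its conditional law under $P$. Then $Q_1$ is fair and $D(P\|Q_1)=D(P'\|P_0)$. Applying $\mathrm{Ent}f\ge\mathrm{Var}\sqrt f$ on two points gives
$$I_h-D(P\|Q_1)\ge\mathbb E_{P_0}\big[\chi(1-\chi)(\sqrt\alpha-\sqrt{\bar\alpha})^2\big]\ge\frac\eta{12}\mathcal D.\tag{6}$$

*The second fair law.* Let $Q^\circ$ draw $C$ with probability $\nu_h(C_X)\pi_R(C_Y)$ and always swap it. It draws $g_C$ from its conditional law under $P$ given $C$ and a swap, whenever that is defined. This law is fair whatever $\nu_h$ is, since $\nu_h$ only determines which tiles of an independent sample of $\pi_R$ are revealed. Put $Q_2=(1-n^{-25})P_0+n^{-25}Q^\circ$.

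On every outcome, $\ln(dP/dQ_2)\le\ln\alpha+2n^{-25}$. On a swap we also have $\ln(dP/dQ_2)\le25\ln n-\ln B$. The latter is at most $\frac34\ln\alpha$ when $\alpha>n^{100}$ and $\alpha\ge B^{-2}$.

The remaining typical components with large $\alpha$ satisfy
$$P(\text{typical},\ n^{100}<\alpha<B^{-2})\le\mathbb E_{P_0}[B^{-2};\ \text{typical, not steady}].$$
To bound this, restart Lemma 5.5 whenever the ratio has moved by more than a factor $2$ since the previous restart. Under $P_0$, a component is typical and has $i$ such moves with probability at most $\delta'^{\,i}$. If it has exactly $i$, then $1/B\le2(2n^3)^i$. So the expectation is at most $\sum_{i\ge1}4(4n^6\delta')^i$, which is negligible.

Typical components are swapped with probability at least $\eta/3$. Hence
$$I_h-D(P\|Q_2)\ge\frac\eta{12}(\mathcal T-n^2\xi_h)-3n^{-25}.\tag{7}$$
By (5), (6) and (7), the better of $Q_1$ and $Q_2$ satisfies the claim. ∎

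**Lemma 5.9 (Entropy Contraction).** *Let $\nu$ and $\nu'$ be the laws of the matching before and after one of the $N$ steps. Then*
$$D(\nu'\|\mu_j)\le\big(1-\Omega(\eta/\ln n)\big)D(\nu\|\mu_j)+n^{-22}.$$

*Proof.* The complete history determines $X$, and its conditional law given $X$ does not depend on $\nu$. So the chain rule gives $\mathbb E\sum_hI_h=D(\nu\|\mu_j)$, where the sum is over the at most $n$ histories encountered.

Consider a second process that draws $\Pi^\circ$ in the same way and then draws each outcome from the fair law of Lemma 5.8. If it reaches a history that is impossible for the algorithm, it completes $X$ by a sample of $\pi_R$. By backward induction and fairness, its output has law exactly $\pi$.

Data processing and the chain rule give $D(\nu'\|\mu_j)\le\mathbb E\sum_hD(P\|Q)$. By Lemma 5.6, $\mathbb E\sum_h\xi_h$ is negligible. ∎

### 5.4 Parallel Implementation

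*Proof of Lemma 3.3.* The initial relative entropy is at most $n^2$. By Lemma 5.9 it is at most $n^{-21}$ after $N$ steps. Pinsker's inequality gives the error bound, with room for the negligible failure probabilities below.

Put $m_j=1+m/s_j^2$. A sample of $\mu_{j+1}$ is stochastically dominated by independent edges whose probabilities are the activities. So it has $O(Lm_j)$ edges w.h.p. By (1), the same bound holds for $|\Pi|$. Every edge of $X$ comes from an earlier guide, so $|X|=O(NLm_j)$. We store all these objects as sorted lists and never list holes.

To generate $\Pi$, take a Poisson process of constant intensity $2/s_j^2$ on the edges with $\theta_e^j<1$ and thin it. The list of these edges and the coefficients of the functions $a_v(t)$ are computed once per level.

We run the greedy process one unit of time at a time. In each round, every marked point that is the earliest remaining one at both of its endpoints is added, and all points at matched vertices are discarded. The number of rounds is at most the length of the longest time-increasing sequence of marked points in which consecutive points share a vertex and all endpoints are unmatched at the start of the interval (compare [BFS12]). By the second claim of Lemma 4.2, w.h.p. the conditional expected number of such sequences of length $k$ is at most $n\,O(1)^k/k!$. So $L$ rounds suffice w.h.p.

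Components are found by pointer jumping. Common holes are ignored, since swapping them has no effect. By Lemma 5.6 we may skip the admissibility test. Each point of $\Pi^\circ$ contributes to $O(1)$ entries of $\ell$ and $J$, so these can be assembled by sorting.

Since $\Sigma$ is SDD, it has an explicit factorization $\Sigma=FF^\top$ with at most two nonzeros per column. As in [CCLPT14, Lemma 3.1], there is one column $\sqrt{|\Sigma_{CC'}|}\,(e_C\pm e_{C'})$ for each nonzero off-diagonal pair, and one column for each diagonal surplus. We obtain $g$ as $c$ plus $F$ times a standard Gaussian vector.

Each of these operations takes $m_jL^{O(1)}$ work and $L^{O(1)}$ depth. ∎

## Appendix A: Reduction to Small Activity

In this appendix hole weights are $1$, activities satisfy $\lambda_e\le\Lambda$, and implicit constants depend only on $\Lambda$. Write $q_v=\mathbb EH_v$ and $\mu_e=\Pr[e\in X]$. For $R\subseteq V$ let
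$$\Psi(R)=\min_{y>0}\ \sum_{v\in R}(y_v-\ln y_v)+\sum_{uv\subseteq R}\lambda_{uv}y_uy_v.$$
The minimizer $p^R$ satisfies $p_v^R(1+\sum_{u\in R}\lambda_{uv}p_u^R)=1$. So Lemma 2.2 applies to the hole weights $p^R_v$ and edge weights $\lambda_{uv}p^R_up^R_v$. In particular $q_v=\Theta(p^V_v)$ and $\mathbb EH_uH_v=\Theta(q_uq_v)$ for $u\ne v$. Hence $\mu_{uv}=\Theta(\lambda_{uv}q_uq_v)$.

The following degree-free bound is due to Chen, Chen and Zhang [CCZ26]. We include a proof of the nonuniform form that we use.

**Lemma A.1.** $\mathrm{Var}(\sum_eb_eX_e)=O(\sum_e\mu_eb_e^2)$.

*Proof.* Let $f=\sum_eb_eX_e$ maximize the variance subject to $\sum_{uv}\lambda_{uv}q_uq_vb_{uv}^2=1$, and let $\tau=\mathrm{Var}f$. Put $w_e=\lambda_eb_e$ and $c_u=\sum_vw_{uv}q_v$. Optimality gives $\mathrm{Cov}(X_{uv},f)=\tau w_{uv}q_uq_v$. Hence $\mathrm{Cov}(H_u,f)=-\tau q_uc_u$, and so $\mathrm{Cov}(\sum_uc_uH_u,f)\le0$.

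Let $\psi=\sum_{uv}w_{uv}(H_u-q_u)(H_v-q_v)$. The identity $\mathbb E[X_{uv}\varphi(X)]=\lambda_{uv}\mathbb E[H_uH_v\varphi(X+uv)]$ yields
$$\tau=\sum_e\mu_eb_e^2+\mathrm{Cov}\Big(\psi+\sum_uc_uH_u,\ f\Big)\le O(1)+\sqrt{\tau\,\mathrm{Var}\,\psi}.$$

For an independent copy $X'$, we have $\psi(X)-\psi(X')=\sum_u(H_u-H'_u)S_u$, where $S_u=\sum_vw_{uv}\big(\frac{H_v+H'_v}2-q_v\big)$ depends only on the union. Averaging over orientations as in Fact 2.1 gives
$$\mathrm{Var}\,\psi\le2\sum_uq_u\,\mathbb E[S_u^2\mid H_u=1].$$
Condition on $H_u=1$. The variance of $S_u$ is $O(\sum_vw_{uv}^2q_v)$, by Fact 2.1 in $G$ and in $G-u$. The conditioning shifts each other $\mathbb EH_v$ by $O(q_v)$, and by at most $2$ in total. So by Cauchy–Schwarz the squared mean of $S_u$ obeys the same bound. Thus $\mathrm{Var}\,\psi=O(1)$, and $\tau=O(1)$. ∎

**Lemma A.2.** *For every edge set $F$, $\Pr[F\subseteq X]\le\prod_{e\in F}O(\mu_e)$.*

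*Proof.* For $v\notin R$ let $\sigma=1+\sum_{u\in R}\lambda_{uv}p_u^R$. Taking $y_v=1/\sigma$ shows that $\Psi(R+v)\le\Psi(R)+1+\ln\sigma$. Lemma 2.2 gives $Z(R+v)/Z(R)\ge\sigma/(1+\Lambda)$. Adding the vertices of a set $S$ one at a time, we get
$$\ln\frac{Z(V)}{Z(V-S)}\ge\Psi(V)-\Psi(V-S)-O(|S|)\ge-\sum_{v\in S}\ln p^V_v-O(|S|).$$
The last step uses the restriction of $p^V$ as a candidate for $\Psi(V-S)$. Now take $S$ to be the vertex set of $F$. ∎

**Lemma A.3.** *For every law $\nu$ on matchings, with edge marginals $\nu_e$,*
$$\sum_e\Big(\nu_e\ln\frac{\nu_e}{\mu_e}-\nu_e+\mu_e\Big)=O\big(D(\nu\|\mu)\big).$$

*Proof.* Let $|b_e|\le1$ and $f=\sum_eb_eX_e$. For $0\le t\le1$, let $y(t)$ be the mean of $\sum_eb_e^2X_e$ under $\mu$ tilted by $e^{tf}$. By Lemma A.1 and Cauchy–Schwarz, the tilted variance of $f$ and $|y'(t)|$ are both $O(y(t))$. Hence $\ln\mathbb E_\mu e^{f-\mathbb E_\mu f}=O(\sum_e\mu_eb_e^2)$.

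We use the variational bound $D(\nu\|\mu)\ge\mathbb E_\nu f-\ln\mathbb E_\mu e^f$. Taking $b_e$ to be a small constant times $\min(\nu_e/\mu_e-1,1)$ gives
$$\sum_e\min\Big\{\frac{(\nu_e-\mu_e)^2}{\mu_e},\ |\nu_e-\mu_e|\Big\}=O\big(D(\nu\|\mu)\big).$$
This handles the edges with $\nu_e\le2\mu_e$. It also bounds $\sum_{e\in F}\nu_e$, where $F$ is the set of the other edges.

Now take $f=\sum_{e\in F}X_e\ln(\nu_e/\mu_e)$. Expanding $e^f$ as a product and using Lemma A.2 gives $\ln\mathbb E_\mu e^f=O(\sum_{e\in F}\nu_e)$. The variational bound then handles the edges of $F$. ∎

*Proof of Lemma 2.3.* Reveal each edge of $X$ at an independent exponential time of rate $1$. If $X\sim\mu$, then at time $t$ the unrevealed edges follow the monomer–dimer law $\mu^t$ of activity $\lambda_0e^{-t}$ on the uncovered vertices.

For $X\sim\nu$, let $\nu^t$ be the corresponding conditional law, and put $y(t)=\mathbb ED(\nu^t\|\mu^t)$. In the two cases edge $e$ is revealed at rates $\nu^t_e$ and $\mu_e^t$. By the chain rule and Lemma A.3,
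$$-y'(t)=\mathbb E\sum_e\Big(\nu_e^t\ln\frac{\nu_e^t}{\mu_e^t}-\nu_e^t+\mu_e^t\Big)=O(y(t)).$$
The constant is absolute once $\lambda_0e^{-t}\le1$. So at $t=\ln(2\lambda_0/\lambda)$ we have $y(t)\ge L^{-O(1)}y(0)$, provided $n$ is large in terms of $\lambda_0$.

One round of field dynamics keeps the edges revealed by this time and resamples the rest at activity $\lambda/2$. The relative entropy after the round is at most that of the revealed set, which is $y(0)-y(t)$. Starting from the empty matching, the relative entropy is at most $n^2$. So $L^{O(1)}$ rounds suffice. ∎

## Appendix B: Computing the Scaling

We use the following result of Peng and Spielman [PS14]. An SDD system with $m'\le n^{O(1)}$ nonzeros and condition number $n^{O(1)}$ can be solved to relative error $\epsilon'$, with constant probability, in $m'\,\mathrm{polylog}(n)\log(1/\epsilon')$ work and $\mathrm{polylog}(n)\log(1/\epsilon')$ depth. Repeating and checking residuals makes the failure probability negligible.

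*Proof of Lemma 2.4.* For $z_v\in[1/2,2]$ and $0<y\le1$, consider the system
$$p_v\Big(z_v+y\sum_{u\sim v}p_u\Big)=1.\tag{8}$$
The iteration $p_v\mapsto1/(z_v+y\sum_up_u)$ is a strict contraction in the sup norm of $\ln p$ on $[1/(2n),2]^V$. So it converges to the unique positive solution $p(y)$.

For complex $y=\zeta^2$ with $\mathrm{Re}\,\zeta>0$, the iteration reads
$$\zeta p_v\mapsto\frac1{z_v/\zeta+\sum_u\zeta p_u}.$$
It preserves the right half-plane, and its iterates satisfy $|p_v|\le1/(z_v\cos\arg\zeta)$. By Vitali's theorem, $p(\cdot)$ extends analytically and is bounded by $4$ on the disc of radius $y/2$ around each positive $y$. So the Maclaurin series of $t\mapsto p(y(1+t))$, truncated at order $2L$, has negligible error for $|t|\le1/4$.

Write the $k$-th coefficient of this series as $(p_vw_v)_v$. Comparing coefficients in (8) gives a system $(I+A)w=b$, where $A_{uv}=yp_up_v$ on edges and $b$ is an explicit convolution of lower coefficients. The matrix $I+A$ is SDD with diagonal surplus $z_vp_v=\Omega(1/n)$. Errors grow by a factor $n^{O(1)}$ per order, so solving each system to accuracy $e^{-L^2}$ suffices.

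Start from $y=e^{-L}$ and $p=\mathbf 1$. Increase $y$ to $\lambda/2$ in $O(L)$ steps, each of ratio at most $5/4$. Initially and after every step, redefine $z$ so that (8) holds exactly. Each redefinition is negligible, so at the end every $|z_v-1|$ is negligible.

Output the edge weights $(\lambda/2)p_up_v$ and the hole weights $z_vp_v$. They sum to $1$ at each vertex, and the activities are $\lambda/(2z_uz_v)\le\lambda$. The stated lower bounds and the total variation bound follow. ∎
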